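# Instance-optimal adaptive space-time finite elements with local time steps for the heat equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the heat equation on parabolically scaled prismatic meshes that are refined locally in space and time. We use the classical Galerkin method, discontinuous in time and of arbitrary order, with its residual estimator and Dörfler marking. For every bulk parameter θ ∈ (0,1), the adaptive loop converges linearly and is instance optimal, without coarsening. With a multilevel iterative solver it attains every achievable algebraic rate at optimal computational cost. The results hold in every dimension, on Lipschitz polytopes, and for discontinuous and incompatible initial data.

## 1. Introduction

A main reason for space-time methods is that meshes can be refined locally in space and time at once. Diening and Storn [8] advocated prismatic meshes with the scaling $h_t\simeq h_x^2$ for singular solutions. They proved quasi-optimality of a DPG method on each given mesh and observed good adaptive rates numerically. The underlying question is whether an adaptive algorithm provably finds near-best meshes of this kind.

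**Known results.** For elliptic problems, optimal rates are classical [1, 3, 4, 23]. See [9] for arbitrary θ < 1, and [6] for instance optimality of a modified maximum strategy. For the heat equation, the best results I know are these.

- *Meshes local in space and time.* Adaptive least-squares methods converge, without a rate [16]. Diening, Stevenson and Storn [7] give a method that is quasi-optimal in fractional norms, with a multilevel preconditioner, but do not analyse the adaptive loop. Gantner, Smeets and Stevenson [15] show that uniform inf-sup stability in the canonical norms cannot be expected without time slabs. Approximation classes are studied in [20].
- *Time slabs.* Optimal adaptivity in time alone is proved in [13]. Feischl, Gräßle and Niederkofler [12] obtain instance optimality in space and time, with an outlined proof and a partial Lean certificate. Their time steps are global in space. They use coarsening, Radau methods with at least two stages, a discrete initial value, and $f$ piecewise in $H^1(H^{-1})$.
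- *Wavelets.* Optimal adaptive methods exist for tensor-product wavelet bases [22].

**What is new.** We prove linear convergence, instance optimality and optimal cost on meshes with local time steps. To my knowledge, no convergence rate was known for an adaptive finite element method on such meshes. Our meshes and those of [12] form different classes: slabs allow other aspect ratios, but no local time steps. Optimality below always refers to parabolically scaled meshes.

The usual proof through estimator reduction and quasi-orthogonality [3, 11] is not available. The time jumps in the estimator carry no mesh-size weight, and the discrete functions are not in $H^{1/2}$ in time. We use three other arguments.

1. We compare each discrete solution with an *average of its predecessors*. Hardy's inequality then gives linear convergence (§6). The averaging was suggested by James's description of super-reflexivity [17].
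2. The estimator is as sparse as the local best-approximation error. This removes any smallness condition on θ (§8).
3. We charge marked cells to cells of a competing mesh that the algorithm *splits within boundedly many steps*. This gives instance optimality (§8).

## 2. The method and the main results

Let $\Omega\subset\mathbb R^d$ be a bounded Lipschitz polytope, $Q=(0,T)\times\Omega$, $\Sigma=[0,T]\times\partial\Omega$ and $L=\partial_t-\Delta$. Let $u\in L^2(H^1_0)\cap H^1(H^{-1})$ solve $Lu=f$, $u(0)=u_0$.

**Meshes.** Let $\mathcal S_j$, $j\ge0$, be nested, conforming, uniformly shape-regular triangulations of $\Omega$ with diameters $\simeq2^{-j}$. Fix $n_0\ge1$. A *cell* of level $j$ is a prism $K=J\times S$, where $S\in\mathcal S_j$ and $J$ is one of $n_04^j$ equal subintervals of $(0,T)$. Put $h_K=2^{-j}$. Two cells *touch* if their closures meet.

A *mesh* $\mathcal T$ is a finite partition of $Q$ into cells such that the levels of touching cells differ by at most one. The mesh of level-0 cells is $\mathcal T_0$. Let $\mathcal T^\circ$ be the set of proper ancestors of cells of $\mathcal T$, and $\mathcal T^\uparrow=\mathcal T\cup\mathcal T^\circ$. Then $\#\mathcal T^\circ\simeq\#\mathcal T-\#\mathcal T_0$.

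**Data.** We assume $f\in L^2(Q)$ and $u_0|_S\in H^s(S)$ for all $S\in\mathcal S_0$, with a fixed $s\in(0,1]$. No boundary condition is imposed on $u_0$.

**Discretization.** Fix $p\ge1$ and $q\ge0$. Let $\mathbb P$ be the polynomials of degree $\le q$ in $t$ and $\le p$ in $x$, and let $\Pi$ be the cellwise $L^2$ projection onto $\mathbb P$. Set
$$V_{\mathcal T}=\{v\in L^2(H_0^1):v|_K\in\mathbb P\text{ for all }K\in\mathcal T\}.$$
Let $W$ consist of the functions in $L^2(H^1_0)$ that are piecewise in $H^1(H^{-1})$ on a finite partition of $(0,T)$. Extend functions by zero outside $Q$, and put $[v]_t=v(t^+)-v(t^-)$. On $W$ define
$$B(w,v)=\int_0^T\langle\partial_tw,v\rangle+(\nabla w,\nabla v)\,dt+\sum_{0\le t<T}([w]_t,v(t^+)),$$
with $\partial_t$ taken piecewise. Then
$$|\!|\!|v|\!|\!|^2:=B(v,v)=\|\nabla v\|_Q^2+\tfrac12\sum_{0\le t\le T}\|[v]_t\|_\Omega^2 .$$
Here $\|\cdot\|_D$ is the $L^2(D)$ norm. The discrete solution $u_{\mathcal T}\in V_{\mathcal T}$ is defined by
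$$B(u_{\mathcal T},v)=(f,v)_Q+(u_0,v(0^+))=B(u,v)\qquad(v\in V_{\mathcal T}).$$
This is the usual discontinuous Galerkin method [24]. For $q=0$ it is implicit Euler with local time steps.

**Error quantities.** For $K=J\times S$ with $J=(a,b)$, let $o(K)=h_K^s\min_{\deg P\le p}|u_0-P|_{H^s(S)}$ if $a=0$, and $o(K)=0$ otherwise. Define
$$\begin{aligned}
\eta(v;K)^2&=h_K^2\|f-Lv\|_K^2+h_K\|[\partial_nv]\|^2_{J\times(\partial S\cap\Omega)}+\|[u-v]_a\|_S^2+o(K)^2,\\
\operatorname{osc}(K)^2&=h_K^2\|f-\Pi f\|_K^2+o(K)^2,\\
\|w\|_{E(K)}^2&=\|\nabla w\|_K^2+\sup_{t\in J}\|w(t)\|_S^2,\\
e(K)^2&=\min_{P\in\mathbb P}\|u-P\|_{E(K)}^2+\operatorname{osc}(K)^2 .
\end{aligned}$$
The jump $[u-v]_a$ equals $-[v]_a$ for $a>0$ and $u_0-v(0^+)$ for $a=0$, so $\eta$ is computable.

Any cell quantity evaluated on a set of cells means its $\ell^2$ sum over that set. Write $\eta_{\mathcal T}(\cdot)=\eta(u_{\mathcal T};\cdot)$ and $\eta_{\mathcal T}=\eta_{\mathcal T}(\mathcal T)$. The total error and the best error with $n$ additional cells are
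$$\mathcal E_{\mathcal T}^2=|\!|\!|u-u_{\mathcal T}|\!|\!|^2+\operatorname{osc}(\mathcal T)^2,\qquad \mathcal E^{\rm opt}(n)=\min_{\#\mathcal T-\#\mathcal T_0\le n}\mathcal E_{\mathcal T}.$$

**Algorithm.** Fix $\theta\in(0,1)$ and $C_{\rm mark}\ge1$. The index $\ell$ abbreviates $\mathcal T_\ell$. For $\ell=0,1,\dots$:

1. Compute $u_{\mathcal T_\ell}$ and its indicators.
2. Choose $\mathcal M_\ell\subset\mathcal T_\ell$ with $\eta_\ell(\mathcal M_\ell)^2\ge\theta\eta_\ell^2$, of minimal cardinality up to the factor $C_{\rm mark}$.
3. Take the smallest subset of $\mathcal T_\ell$ that contains $\mathcal M_\ell$ and, with each cell, all coarser cells of $\mathcal T_\ell$ touching it. Replace these cells by their children. This gives a mesh $\mathcal T_{\ell+1}$.

Constants depend only on $\Omega,T,n_0,(\mathcal S_j),p,q,s$ and the parameters of the algorithm. They do not depend on the data.

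**Theorem 1.** On every mesh, $\mathcal E_{\mathcal T}\simeq\eta_{\mathcal T}\simeq e(\mathcal T)$.

**Theorem 2.** For every $\theta\in(0,1)$ there are $C,c>0$ and $\rho<1$ such that, for all $\ell,n\ge0$:

(a) $\mathcal E_{\ell+n}\le C\rho^n\mathcal E_\ell$;

(b) $\mathcal E_\ell\le C\,\mathcal E^{\rm opt}\big(c(\#\mathcal T_\ell-\#\mathcal T_0)\big)$.

**Theorem 3.** Theorem 2 also holds for the meshes of the inexact algorithm in §9. Suppose that $A_r=\sup_n(n+1)^r\mathcal E^{\rm opt}(n)<\infty$ for some $r>0$. Given ${\rm tol}>0$, that algorithm returns $\mathcal T$ and $v\in V_{\mathcal T}$ with
$$\|\nabla(u-v)\|_Q+\eta(v;\mathcal T)\lesssim{\rm tol}$$
in at most $C_r\big(1+(A_r/{\rm tol})^{1/r}\big)$ operations. Each local integral of the data counts as one operation.

## 3. Tools

Distances are parabolic, $|t-t'|^{1/2}+|x-x'|$. We write $h$ for the local mesh size and $\Lambda$ for the time-independent affine functions.

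Let $\mathcal N(K)$ be the cells of $\mathcal T$ touching $K\in\mathcal T$, and let $\mathcal N^r$ denote the iterates. For fixed $r$, the set $\mathcal N^r(K)$ has boundedly many cells, all of size $\simeq h_K$. Every cell of the next finer level that touches $K$ lies in a cell of $\mathcal N(K)$. Hence there is $c_0>0$ such that:

**(G)** Only cells of $\mathcal N(K)$ come within distance $c_0h_K$ of $K$. If $K$ is within that distance of $\Sigma$ or of $\{t=0\}$, it touches that set.

Let $\eta^0$ be $\eta$ for zero data, and let $\eta^*$ be its time reverse:
$$\eta^*(v;K)^2=h_K^2\|\partial_tv+\Delta v\|_K^2+h_K\|[\partial_nv]\|^2_{J\times(\partial S\cap\Omega)}+\|[v]_b\|_S^2 .$$
The map $v\mapsto\eta(v;K)$ is convex, and $\eta(v+w;K)\le\eta(v;K)+\eta^0(w;K)$.

Let $v\in V_{\mathcal T}$ and $w\in W$. Integration by parts in space, and for (2) also in time, together with the trace inequality gives
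$$|B(u-v,w)|\lesssim\sum_K\eta(v;K)\|w\|_{E(K)},\qquad |B(v,w)|\lesssim\sum_K\eta^0(v;K)\|w\|_{E(K)},\tag{1}$$
$$B(w,v)=\sum_KB_K(w,v),\qquad|B_K(w,v)|\lesssim\|w\|_{E(K)}\,\eta^*(v;K),\tag{2}$$
with bilinear $B_K$. Put $|v|_K^2=\|\nabla v\|_K^2+h_K^2\|\partial_tv\|_K^2+\|[v]_a\|_S^2$. Inverse estimates give
$$\eta^0(v;K)\lesssim|v|_{\mathcal N(K)},\qquad \eta^0(v;K)+\eta^*(v;K)+\|v\|_{E(K)}\lesssim h_K^{-1}\|v\|_{\mathcal N(K)}.\tag{3}$$

Part (a) of the next lemma adapts Veeser's localization of best errors [25].

**Lemma 4.** (a) There is a linear projection $I=I\Pi:L^2(Q)\to V_{\mathcal T}$ with $\|Iw\|_K\lesssim\|w\|_{\mathcal N^2(K)}$ and
$$\|w-Iw\|_{E(K)}\lesssim\sum_{K'\in\mathcal N^2(K)}\min_{P\in\mathbb P}\|w-P\|_{E(K')}\qquad(w\in W).$$
It reproduces $\Lambda$ on $K$ if $\mathcal N^2(K)$ does not touch $\Sigma$.

(b) If $P$ is cellwise in $\mathbb P$, then
$$\|hP\|_Q\lesssim\sup_{v\in V_{\mathcal T}}\frac{(P,v)_Q}{\|h^{-1}v\|_Q}+\operatorname{var}(P),\qquad \operatorname{var}(P)^2:=\sum_Kh_K^4\|\nabla P\|_K^2+h_K^3\|[P]\|^2_{J\times\partial S}.$$
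On $\Sigma$, the jump $[P]$ means the trace.

*Proof.* A *node* of $K=J\times S\in\mathcal T$ is a pair $\nu=(J,z)$, where $z$ is a degree-$p$ Lagrange point of $S$. It is *hanging* if $J\times\{z\}$ lies in the closure of a coarser cell $J'\times S'\in\mathcal T$, and *free* otherwise.

In the hanging case, let $G$ be the smallest closed face of $S'$ containing $z$. All nodes $(J',z')$ with $z'\in G$ are free. Otherwise a cell two levels coarser than $K$ would touch the parent of $K$, contradicting the grading.

Prescribe polynomials $c_\nu(t)$ of degree $\le q$ at the free nodes, with $c_\nu=0$ on $\Sigma$. At hanging nodes use Lagrange interpolation on $G$. The traces match across lateral faces, so this defines an element of $V_{\mathcal T}$. For each free node choose a cell $K_\nu$ having that node.

(a) Put $P=\Pi w$ and $c_\nu=P|_{K_\nu}(\cdot,z)$ off $\Sigma$. Stability, the projection property and reproduction are immediate.

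At a fixed time, the cells containing a point $z$ are connected through common faces containing $z$. If $z\in\partial\Omega$, one of them has a boundary face containing $z$. So each nodal value of $(P-Iw)|_K$ is a bounded combination of values of $[P]$ on lateral faces within $\mathcal N^2(K)$. Since $[P]=[P-w]$, inverse and trace estimates give $\|P-Iw\|_{E(K)}\lesssim\|w-P\|_{E(\mathcal N^2(K))}$. Finally, $\Pi$ is bounded in $E(K)$.

(b) Use the construction with $p=1$ and the values $h_{K_\nu}^2c_\nu$, where $c_\nu$ is obtained from $P$ as in (a). The resulting $v$ satisfies $\|h^{-1}v\|_Q\lesssim\|hP\|_Q$. On $K$, it is pointwise a convex combination of values $h_{K_\nu}^2c_\nu(t)$ with $h_K\le h_{K_\nu}\le2h_K$. The same chains of faces bound $h_K\|c_\nu-P\|_K$ by the part of $\operatorname{var}(P)$ on $\mathcal N^2(K)$. Hence
$$(P,v)_Q\ge\|hP\|_Q^2-C\|hP\|_Q\operatorname{var}(P).\qquad∎$$

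**Lemma 5.** For $v\in V_{\mathcal T}$ there is $v^\sharp\in C^\infty(\overline Q)$, vanishing near $\Sigma$ and near $t=0$, such that on each $K\in\mathcal T$
$$|v-v^\sharp|+\sum_{1\le2i+|\alpha|\le3}h_K^{2i+|\alpha|}|\partial_t^i\partial_x^\alpha v^\sharp|\lesssim h_K^{-d/2}|v|_{\mathcal N(K)}.$$
In particular, $\|v-v^\sharp\|_{E(K)}+\|\nabla v^\sharp\|_K+h_K\|Lv^\sharp\|_K\lesssim|v|_{\mathcal N(K)}$.

*Proof.* Take a smooth partition of unity $(\zeta_K)$, with $\zeta_K$ supported within distance $c_0h_K$ of $K$ and with parabolically scaled derivatives. Put $v^\sharp=\sum c_K\zeta_K$. Here $c_K=0$ if $K$ touches $\Sigma$ or $\{t=0\}$, and otherwise $c_K$ is the mean of $v$ on $K$.

By inverse estimates, $h_K^{-d/2}|v|_K$ controls the oscillation of $v$ on $K$ and the supremum of its jump on the bottom of $K$. At a common point of two cells, their polynomials differ by at most a time jump. Also $v=0$ on $\Sigma$ and $v(0^+)=[v]_0$. Thus $|v-c_{K'}|\lesssim h_K^{-d/2}|v|_{\mathcal N(K)}$ on $K$ for every $K'\in\mathcal N(K)$. The claim follows from (G) and $\sum\zeta_K=1$. ∎

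## 4. Error, estimator and best approximation

**Lemma 6.** For $v\in V_{\mathcal T}$,
$$\eta(v;K)\lesssim\|u-v\|_{E(\mathcal N(K))}+\operatorname{osc}(\mathcal N(K)).\tag{4}$$
In particular, $\eta(Iu;K)\lesssim e(\mathcal N^3(K))$. Moreover, $\eta_{\mathcal T}\lesssim\mathcal E_{\mathcal T}$.

*Proof.* We modify Verfürth's bubble argument [26]. Put $\varepsilon=u-v$ and, cellwise, $r=f-Lv$. Each lateral face is a union of boundedly many pieces $\Gamma=J\times G$ of the following kind: $\Gamma$ is a full face of two cells (one on $\Sigma$), each of which is a cell of $\mathcal T$ or a child of one. Let $\omega$ be the union of these cells, and let $b_J,b_S,b_G$ be the standard bubbles.

For $m\in L^2(J)$, define the polynomial $a_m(t)$ of degree $\le q$ by
$$\int_Ja_mb_J\pi=-\int_Jm\,(b_J\pi)'\qquad(\deg\pi\le q).$$
Let $\phi$ vanish on the lateral boundary of $\omega$ and be $b_J$ times a polynomial of degree $\le q$ in time. Then
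$$(r-a_m,\phi)_\omega-([\partial_nv],\phi)_\Gamma=-(\varepsilon-m,\partial_t\phi)_\omega+(\nabla\varepsilon,\nabla\phi)_\omega .$$
First take $\phi=b_Jb_S(\Pi r-a_m)$. For interior faces, then take $b_Jb_G$ times an extension of $[\partial_nv]$. This gives
$$h\|\Pi r-a_m\|_\omega+h^{1/2}\|[\partial_nv]\|_{\Gamma\setminus\Sigma}\lesssim h^{-1}\|\varepsilon-m\|_\omega+\|\nabla\varepsilon\|_\omega+h\|f-\Pi f\|_\omega .$$
Norms of polynomials on a cell and on a child are equivalent, so $m=0$ yields (4).

Now let $v=u_{\mathcal T}$, and let $m(t)$ be the mean of $\varepsilon(t)$ over $G$. Then $h^{-1}\|\varepsilon-m\|_\omega\lesssim\|\nabla\varepsilon\|_\omega$. The function $a_m$ does not depend on $x$, and it is zero if $\Gamma\subset\Sigma$. Hence $\operatorname{var}(\Pi r)$ and the normal-jump terms of $\eta_{\mathcal T}$ are $\lesssim\mathcal E_{\mathcal T}$. The time jumps are part of $\mathcal E_{\mathcal T}$.

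For $w\in V_{\mathcal T}$, the identity $B(\varepsilon,w)=0$ expresses $(\Pi r,w)_Q$ through these two kinds of jumps. So $|(\Pi r,w)_Q|\lesssim\mathcal E_{\mathcal T}\|h^{-1}w\|_Q$. Lemma 4(b) gives $\|h\Pi r\|_Q\lesssim\mathcal E_{\mathcal T}$. ∎

We use the following facts for Lipschitz domains, the Dirichlet Laplacian and $0<\sigma<1/2$ [18, 21]. Extension by zero is bounded on $H^\sigma$, and
$$D((-\Delta)^{\sigma/2})=H^\sigma(\Omega),\qquad D((-\Delta)^{(1+\sigma)/2})\hookrightarrow H^{1+\sigma}(\Omega).\tag{5}$$

**Lemma 7.** For $K\in\mathcal T$, summing over cells of all levels,
$$\sum_{K'\subseteq K}e(K')^2\lesssim Z^2,\qquad Z:=\|\nabla(u-u_{\mathcal T})\|_{\mathcal N(K)}+\eta_{\mathcal T}(\mathcal N(K)).$$

*Proof.* Write $K=(a,b)\times S$, $h=h_K$ and $\varepsilon=u-u_{\mathcal T}$. Fix $0<\sigma<\min(s,1/2)$.

*Step 1: localization.* Let $U\subset\mathbb R^d$ be the $(c_0h/2)$-neighbourhood of $S$. Put $a'=\max(0,a-c_0^2h^2/4)$ and $\omega=(a',b)\times(U\cap\Omega)$. By (G), $\omega$ meets only cells of $\mathcal N(K)$. So on $\omega$ the error has boundedly many time jumps, each of norm $\lesssim Z$. Between them, $L\varepsilon$ is the cell residual plus a face density. Their $L^2$ norms are $\lesssim h^{-1}Z$ and $\lesssim h^{-1/2}Z$, respectively.

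Take a scaled cutoff $\zeta\in C_c^\infty(U)$ with $\zeta\ge0$ and $\zeta=1$ on $S$. There is a constant $c$ with $\|\varepsilon-c\|_\omega\lesssim hZ$. If $S$ touches $\partial\Omega$, take $c=0$ and use Friedrichs' inequality. Otherwise $U\subset\Omega$. Testing the equation with $\zeta$ shows that $m(t)=(\varepsilon(t),\zeta)/(1,\zeta)$ has variation $\lesssim h^{-d/2}Z$ on $(a',b)$. Take $c=m(a'^+)$ and use Poincaré's inequality. If $a=0$, then also $|c|\lesssim h^{-d/2}Z$.

*Step 2: regularity.* Let $\vartheta(t)=1$ on $[a,b]$. If $a>0$, let $\vartheta$ rise linearly from $0$ on $[a',a]$. Put $y=\vartheta\zeta(\varepsilon-c)$ and $A=-\Delta+h^{-2}$. Between jump times,
$$\partial_ty+Ay=g_1+g_2,$$
where $\|g_1\|_\omega\lesssim h^{-1}Z$ and $g_2$ is a face density of norm $\lesssim h^{-1/2}Z$.

On a face $G$ of size $h$ we have $\|\phi\|_G^2\lesssim\|\phi\|_\Omega\|A^{1/2}\phi\|_\Omega$. Apply this to the dyadic spectral pieces of $\phi$ and sum. Since $\sigma<1/2$, we get $\|\phi\|_G\lesssim h^{1/2-\sigma}\|A^{(1-\sigma)/2}\phi\|_\Omega$. Together with $A\ge h^{-2}$, this gives
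$$\|A^{(\sigma-1)/2}(g_1+g_2)\|_{L^2L^2}\lesssim h^{-\sigma}Z .$$

The initial value and the jumps of $y$ are sums of boundedly many functions $1_{S'}\psi$. Here $S'$ is a simplex of size $\simeq h$, and $\|\psi\|_{S'}+h^\sigma|\psi|_{H^\sigma(S')}\lesssim Z$. This follows from inverse estimates and, at $t=0$, from the term $o$ in the estimator. By (5), $\|A^{\sigma/2}(1_{S'}\psi)\|_\Omega\lesssim h^{-\sigma}Z$. The energy estimate for $A^{\sigma/2}y$, applied on the successive intervals, yields
$$\sup_t\|A^{\sigma/2}y\|_\Omega+\|A^{(1+\sigma)/2}y\|_{L^2L^2}+\|A^{(\sigma-1)/2}\partial_ty\|_{L^2L^2}\lesssim h^{-\sigma}Z .$$
In particular $\|y\|_{E(K)}\lesssim Z$. Since $u-y\in\mathbb P$ on $K$, we obtain $e(K)\lesssim Z$.

Put $\alpha=(1+\sigma)/2$. On any interval, and for any $\mu>0$, scalar functions satisfy $|\phi|_{H^\alpha}^2\lesssim\mu^{2\alpha}\|\phi\|^2+\mu^{2\alpha-2}\|\phi'\|^2$. Apply this to each eigencomponent of $y$, with $\mu$ the eigenvalue of $A$, and use (5). On each quarter $J$ of $(a,b)$, which contains no jump time, we get
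$$|y|_{H^\alpha(J;L^2(S))}+|\nabla y|_{L^2(J;H^\sigma(S))}\lesssim h^{-\sigma}Z .$$

*Step 3: approximation.* For $K'=J'\times S'\subsetneq K$,
$$\min_{\lambda\in\Lambda}\|y-\lambda\|_{E(K')}\lesssim h_{K'}^\sigma\big(|y|_{H^\alpha(J';L^2(S'))}+|\nabla y|_{L^2(J';H^\sigma(S'))}\big).$$
To see this, let a bar denote the time mean, let $\pi$ be the spatial $L^2$ projection onto affine functions, and take $\lambda=\pi\bar y$. For the supremum, write $y-\lambda=(y-\bar y)+\overline{y-\pi y}$ and use $\alpha>1/2$. For the gradient, write $y-\lambda=(y-\pi y)+\pi(y-\bar y)$.

Squared Slobodeckij seminorms are superadditive. So the $j$th generation below $K$ contributes $\lesssim4^{-\sigma j}Z^2$ to the approximation terms, and at most $4^{-sj}\operatorname{osc}(K)^2$ to the oscillation terms. Sum over $j$. ∎

**Proof of Theorem 1.** Lemmas 6 and 7 give $\eta_{\mathcal T}+e(\mathcal T)\lesssim\mathcal E_{\mathcal T}$. By Galerkin orthogonality, (1) and Lemma 4,
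$$|\!|\!|u-u_{\mathcal T}|\!|\!|^2=B(u-u_{\mathcal T},u-Iu)\lesssim\eta_{\mathcal T}\,e(\mathcal T).$$
Also $\operatorname{osc}(\mathcal T)^2\le\eta_{\mathcal T}e(\mathcal T)$. Hence $\mathcal E_{\mathcal T}^2\lesssim\eta_{\mathcal T}e(\mathcal T)$, and the three quantities are equivalent. ∎

It follows that
$$\sum_{K\in\mathcal T}\sum_{K'\subseteq K}e(K')^2\lesssim\eta_{\mathcal T}^2,\qquad\text{and}\qquad\eta_{\hat{\mathcal T}}\lesssim\eta_{\mathcal T}\ \text{ whenever }\hat{\mathcal T}\text{ refines }\mathcal T.\tag{6}$$

## 5. Stability in a multiscale norm

Let $(t_K,x_K)$ be the centre of $K$. Fix $R$ so large that the following sets lie within distance $Rh_K$ of it:

- $\mathcal N^{11}(K)$, in any mesh containing $K$;
- all cells of the parent's level that touch the parent of $K$;
- all of $Q$, if $K$ has level 0.

Put $C_K=\{|t-t_K|<(2Rh_K)^2,\ |x-x_K|<2Rh_K\}$ and
$$\beta^\infty_K(w)=h_K^{-1}\min_{\lambda\in\Lambda}\|w-\lambda\|_{C_K}.$$
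Define $\beta_K$ and $\beta'_K$ in the same way, with $C_K$ restricted to $0<t<2T$ and to $-T<t<T$, respectively. These quantities do not depend on the mesh. Set
$$\|v\|_{Y(\mathcal T)}^2=\sum_{K\in\mathcal T^\uparrow}\beta_K(v)^2,\qquad\|v\|_{X(\mathcal T)}^2=\sum_{K\in\mathcal T^\uparrow}\beta'_K(v)^2 .$$

Let $v\in L^2(Q)$. Suppose that $\Sigma$ or $\{t=T\}$ is within distance $Rh_K$ of the centre of $K$. Then $v$ vanishes on a fixed fraction of the set defining $\beta_K$. The norm of $\lambda$ on that fraction controls its norm on $C_K$, so
$$h_K^{-1}\|v\|_{C_K}\lesssim\beta_K(v).\tag{7}$$

For $w$ on $\mathbb R^{1+d}$ with Fourier variables $(\tau,\xi)$, put $\varrho=|\tau|+|\xi|^2$ and $\|w\|_H^2=\int\varrho|\hat w|^2$. Part (a) below is a parabolic form of Dorronsoro's inequality [10].

**Lemma 8.** (a) For each level $i$,
$$\sum_{K\text{ of level }i}\beta_K^\infty(w)^2\lesssim\int\min(4^i,4^{-i}\varrho^2)|\hat w|^2 .$$
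Hence the sum over all cells is $\lesssim\|w\|_H^2$.

(b) For $v\in L^2(Q)$, we have $\|v\|_X+\|v\|_Y\lesssim\|h^{-1}v\|_Q$.

(c) For $v\in L^2(Q)$, $K_0\in\mathcal T$ and $K\in\mathcal N^8(K_0)$,
$$h_K^{-1}\|v-Iv\|_K+\eta^*(Iv;K)\lesssim\beta_{K_0}(v).$$
The same holds with $\eta^0,\beta'$ in place of $\eta^*,\beta$.

*Proof.* (a) Let $w_i$ be the Fourier truncation of $w$ to $\varrho\le4^i$. Poincaré's inequality gives
$$\beta_K^\infty(w)\lesssim2^i\|w-w_i\|_{C_K}+2^{-i}\big(\|\partial_tw_i\|_{C_K}+\|\nabla^2w_i\|_{C_K}\big).$$
The cylinders of one level have bounded overlap. Apply Plancherel's theorem.

(b) If $K\in\mathcal T^\uparrow$ and $C_K$ meets $K_1\in\mathcal T$, then $h_K\gtrsim h_{K_1}$ by (G) and the grading. So $\sum_{K\in\mathcal T^\uparrow}h_K^{-2}1_{C_K}\lesssim h^{-2}$ on $Q$.

(c) By (3) and Lemma 4, the left side is $\lesssim h_K^{-1}\|v\|_{\mathcal N^3(K)}$. If $\mathcal N^3(K)$ touches $\Sigma$ or $K$ touches $\{t=T\}$, use (7). Otherwise the left side is unchanged when $\lambda\in\Lambda$ is subtracted from $v$. ∎

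The next proof uses the Hilbert transform in time, a device going back to Kaplan [19].

**Proposition 9.** For $\delta\in V_{\mathcal T}$,
$$|\delta|_{\mathcal T}+\|\delta\|_X\lesssim M:=\sup_{v\in V_{\mathcal T}}\frac{B(\delta,v)}{\|v\|_Y}.$$

*Proof.* Reflect $\mathcal T$ across $t=T$ to obtain a mesh $\mathcal T_2$ of $Q_2=(0,2T)\times\Omega$. By Hahn–Banach, $B(\delta,\cdot)$ extends to a functional on $V_{\mathcal T_2}$ bounded by $M\|\cdot\|_{Y(\mathcal T_2)}$. Solve the discrete problem on $Q_2$ with this right-hand side. Testing with $V_{\mathcal T}$ shows that the solution equals $\delta$ on $Q$. We call it $\delta$ again and work on $Q_2$, where §3 and Lemma 8(a),(b) apply unchanged.

Testing with $\delta$ gives
$$|\!|\!|\delta|\!|\!|^2\le M\|\delta\|_Y.\tag{8}$$
The function $\partial_t\delta$ has no lateral jumps, so $\operatorname{var}(\partial_t\delta)\lesssim\|\nabla\delta\|$. The discrete equation and Lemma 8(b) give $|(\partial_t\delta,v)|\lesssim(M+|\!|\!|\delta|\!|\!|)\|h^{-1}v\|$ for discrete $v$. By Lemma 4(b),
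$$D:=|\delta|_{\mathcal T_2}\lesssim M+|\!|\!|\delta|\!|\!|.\tag{9}$$

Extend $w=\delta^\sharp$ evenly across $t=2T$ and by zero elsewhere. It is Lipschitz with compact support. Let $\tilde w$ be its Hilbert transform in time, with the sign for which $\int\partial_tw\,\tilde w=\int|\tau||\hat w|^2$. Then $\tilde w$ is odd about $2T$, vanishes for $x\notin\Omega$, and satisfies $\|\tilde w\|_H=\|w\|_H$. By symmetry,
$$\|w\|_H^2\le2|(Lw,\tilde w)_{Q_2}|+4\|\nabla w\|_{Q_2}^2 .$$

Put $v=I(\tilde w|_{Q_2})$. The proof of Lemma 8(c) gives
$$h_K^{-1}\|\tilde w-v\|_K+\eta^*(v;K)\lesssim\beta_K^\infty(\tilde w).$$
For cells touching $t=2T$, oddness replaces (7): $\tilde w$ is orthogonal to $\Lambda$ on the union of $\mathcal N^3(K)$ and its mirror image. By Lemma 8(a),(b),
$$\|h^{-1}(\tilde w-v)\|+\eta^*(v;\mathcal T_2)+\|v\|_Y\lesssim\|w\|_H .$$
Since $w$ is smooth and $w(0)=0$,
$$(Lw,\tilde w)_{Q_2}=(Lw,\tilde w-v)_{Q_2}+B(w-\delta,v)+B(\delta,v).$$
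By Lemma 5 and (2), the right side is $\lesssim(D+M)\|w\|_H$. Hence $\|w\|_H\lesssim D+M$.

Write $\delta=w+(\delta-w)$ and recall that $w=0$ for $t<0$. Lemma 8 gives $\|\delta\|_{Y(\mathcal T_2)}+\|\delta\|_{X(\mathcal T)}\lesssim D+M$. With (8) and (9), this yields $|\!|\!|\delta|\!|\!|\lesssim M$, and the claim follows. ∎

## 6. Linear convergence

We first transfer a discrete solution to an arbitrary finer mesh. The numbers $g_{\mathcal T}(K)$ below do not depend on the finer mesh. For $K'\subseteq K$ put
$$\kappa(K',K)=\frac{h_{K'}}{h_K}\Big(\frac{|K'|}{|K|}\Big)^{1/2}.$$

**Lemma 10.** There are numbers $g_{\mathcal T}(K)\ge0$, $K\in\mathcal T$, with $g_{\mathcal T}(\mathcal T)\lesssim\eta_{\mathcal T}$ and the following property. For every refinement $\hat{\mathcal T}$ there are $w\in V_{\hat{\mathcal T}}$ and numbers $e^+(K')$, with $e^+(\hat{\mathcal T})\lesssim e(\hat{\mathcal T}\setminus\mathcal T)$, such that
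$$\eta(w;K')\lesssim\kappa(K',K)g_{\mathcal T}(K)+e^+(K')\qquad(\hat{\mathcal T}\ni K'\subseteq K\in\mathcal T),\tag{10}$$
$$|B(u-w,v)|\lesssim\sum_{K\in\mathcal T\setminus\hat{\mathcal T}}g_{\mathcal T}(K)\beta_K(v)+e(\hat{\mathcal T}\setminus\mathcal T)\|v\|_{Y(\hat{\mathcal T})}\qquad(v\in V_{\hat{\mathcal T}}).\tag{11}$$

*Proof.* Hats refer to $\hat{\mathcal T}$. Put $\delta=u_{\mathcal T}-Iu$. On $V_{\mathcal T}$ we have $B(\delta,\cdot)=B(u-Iu,\cdot)$. So (2), Lemma 8(c) and Proposition 9 give $|\delta|_{\mathcal T}\lesssim e(\mathcal T)$. Define
$$\gamma(K)=\eta_{\mathcal T}(K)+e(K)+|\delta|_K,\qquad g_{\mathcal T}(K)=\gamma(\mathcal N^{13}(K)),\qquad e^+(K')=e(\hat{\mathcal N}^3(K')\setminus\mathcal T).$$
The stated bounds on their sums hold by Theorem 1 and finite overlap.

*Construction.* Let $\mathcal R=\mathcal T\setminus\hat{\mathcal T}$, and let $\chi$ be the indicator function of $\mathcal N^6(\mathcal R)$. Set
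$$\psi=\delta^\sharp,\qquad z=u+\psi-u_{\mathcal T},\qquad y=\hat I(\chi z),\qquad w=u_{\mathcal T}+y .$$
If $K'\subseteq K$, then $\hat{\mathcal N}^r(K')$ is covered by $\mathcal N^r(K)$. Therefore
$$w=\hat Iu+\hat I\psi\ \text{ on }\mathcal N^4(\mathcal R),\qquad y=0\ \text{ outside }\mathcal N^8(\mathcal R).$$
Since $z=(u-Iu)+(\psi-\delta)$, we have $\|z\|_{E(K)}\lesssim\gamma(\mathcal N^2(K))$.

*Local bounds.* For $\hat{\mathcal T}\ni K'\subseteq K\in\mathcal T$ and $\kappa=\kappa(K',K)$, we claim
$$\|u-\hat Iu\|_{E(K')}+\eta(\hat Iu;K')\lesssim e^+(K')+\kappa\,\gamma(\mathcal N^4(K)),\tag{12}$$
$$\|\psi-\hat I\psi\|_{E(K')}+\eta^0(\hat I\psi;K')\lesssim\kappa\,\gamma(\mathcal N^4(K)).\tag{13}$$
The left side of (12) is $\lesssim e(\hat{\mathcal N}^3(K'))$. If this patch contains a cell of $\mathcal T$, then that cell is in $\mathcal N^3(K)$ and $\kappa\simeq1$. This proves (12).

On each cell of $\hat{\mathcal N}^3(K')$, Lemma 5 and Taylor's formula bound both $\min_\Lambda\|\psi-\lambda\|_E$ and $h_{K'}\|L\psi\|$ by $C(h_{K'}/h_K)^{2+d/2}\gamma(\mathcal N^4(K))$. Lemma 4, and (4) for the solution $\psi$ with data $(L\psi,0)$, give (13).

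For $K\in\mathcal R$, estimates (12) and (13) imply (10). For $K\in\mathcal T\cap\hat{\mathcal T}$, estimate (3) and the stability of $\hat I$ give
$$\|y\|_{E(K)}+\eta(w;K)\lesssim\gamma(\mathcal N^5(K)).$$
This proves (10) in the remaining case. On $K\in\mathcal R$ we have $y=z-(u-\hat Iu)-(\psi-\hat I\psi)$. Since $\|\cdot\|_E^2$ is subadditive over subcells, every $K\in\mathcal T$ satisfies
$$\|y\|_{E(K)}^2\lesssim\gamma(\mathcal N^5(K))^2+\sum_{\hat{\mathcal T}\ni K'\subseteq K}e^+(K')^2.\tag{14}$$

*Proof of (11).* Put $\phi=v-Iv$, which vanishes outside $\mathcal N^2(\mathcal R)$. Galerkin orthogonality on $\mathcal T$ gives
$$B(u-w,v)=-B(y,Iv)+B(u-\hat Iu,\phi)-B(\hat I\psi,\phi).$$
The first term satisfies the bound in (11), by (2), (14) and Lemma 8(c). By (1)–(3), (12) and (13), the other two terms are bounded by a constant times
$$\sum_{K'\in\hat{\mathcal T}}e^+(K')\eta^*(\phi;K')+\sum_{K\in\mathcal N^3(\mathcal R)}\gamma(\mathcal N^4(K))\sum_{\hat{\mathcal T}\ni K'\subseteq K}\frac{\kappa(K',K)}{h_{K'}}\|\phi\|_{\hat{\mathcal N}(K')}.$$
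For the first sum, use $\eta^*(\phi;\hat{\mathcal T})\le\eta^*(v;\hat{\mathcal T})+\eta^*(Iv;\mathcal T)\lesssim\|v\|_{Y(\hat{\mathcal T})}$. By Cauchy–Schwarz, the last inner sum is $\lesssim h_K^{-1}\|v-Iv\|_{\mathcal N(K)}$. By Lemma 8(c), this is $\lesssim\beta_{K_0}(v)$ for any $K_0\in\mathcal R\cap\mathcal N^3(K)$. ∎

**Proof of Theorem 2(a).** Write $g_k=g_{\mathcal T_k}$, extended by zero to all other cells.

*Step 1: averaging.* Fix $1\le n\le m$. For $m-n<k\le m$, let $w_k\in V_{\mathcal T_m}$ be the transfer from $\mathcal T_k$ to $\mathcal T_m$. Put
$$\bar w=\frac1n\sum_{k=m-n+1}^mw_k,\qquad G_{m,n}(K)=\frac1n\sum_{k=m-n+1}^mg_k(K),\qquad b_{m,n}=e(\mathcal T_m\setminus\mathcal T_{m-n+1}).$$
Average (11) and apply Proposition 9. This gives
$$|u_{\mathcal T_m}-\bar w|_{\mathcal T_m}\lesssim G_{m,n}(\mathcal T_m^\circ)+b_{m,n}.$$
Next average (10), using convexity. By Cauchy–Schwarz,
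$$\Big(\sum_{K\supseteq K'}\kappa(K',K)G_{m,n}(K)\Big)^2\le\frac43\sum_{K\supseteq K'}\frac{|K'|}{|K|}G_{m,n}(K)^2 .$$
Sum over the disjoint cells $K'\in\mathcal M_m$. These cells and their ancestors belong to $\mathcal T_{m+1}^\circ$. Hence $\eta(\bar w;\mathcal M_m)\lesssim G_{m,n}(\mathcal T_{m+1}^\circ)+b_{m,n}$. With (3) and the marking criterion,
$$\theta\eta_m^2\lesssim G_{m,n}(\mathcal T_{m+1}^\circ)^2+b_{m,n}^2.\tag{15}$$

*Step 2: summation.* Fix $\ell\le\ell'$ and $N\ge n$, and sum (15) over $\ell+N\le m\le\ell'$. A given cell lies in $\mathcal T_m\setminus\mathcal T_{m-n+1}$ for at most $n$ values of $m$. So $\sum_mb_{m,n}^2\lesssim n\eta_\ell^2$ by (6).

Suppose $K$ is split in step $k_K\le\ell'$. For $i\ge1$, put $x_i(K)=g_{k_K-i+1}(K)$ if $k_K-i+1\ge\ell$, and $x_i(K)=0$ otherwise. Then
$$\sum_K\sum_ix_i(K)^2\lesssim\sum_{k=\ell}^{\ell'}\eta_k^2 .$$
The cell $K$ contributes to the first term of (15) only if $k_K\le m<k_K+n$. In that case $G_{m,n}(K)\le\frac1n\sum_{i\le n}x_i(K)$. Therefore
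$$\frac\theta n\sum_{m=\ell+N}^{\ell'}\eta_m^2\lesssim\sum_K\Big(\frac1n\sum_{i\le n}x_i(K)\Big)^2+\eta_\ell^2 .$$
Now sum over $n=1,\dots,N$ and use Hardy's inequality $\sum_n(\frac1n\sum_{i\le n}x_i)^2\le4\sum_ix_i^2$. We obtain
$$\theta\log N\sum_{m=\ell+N}^{\ell'}\eta_m^2\le C\sum_{k=\ell}^{\ell'}\eta_k^2+CN\eta_\ell^2,$$
with $C$ independent of $N$.

Choose $N$ with $\theta\log N\ge2C$. Bound the terms with $k<\ell+N$ by (6), and absorb the others. This gives $\sum_{k\ge\ell}\eta_k^2\le C'\eta_\ell^2$. The tails of this series thus contract by the factor $1-1/C'$, so $\eta_{\ell+n}^2\le C'(1-1/C')^n\eta_\ell^2$. ∎

## 7. A well-conditioned multilevel matrix

We use generating systems of BPX type [2]; compare [7]. A *hat* of level $j$ is the product of a piecewise linear hat on $\mathbb R$, centred at a level-$j$ time node $t_\nu\in[0,T]$, and the hat of an interior vertex of $\mathcal S_j$. Scale it to have $L^2$ norm $2^{-j}$. *Trial* hats have $t_\nu>0$ and *test* hats have $t_\nu<T$.

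A hat is *active* if all level-$j$ cells in its support belong to $\mathcal T^\uparrow$. Active hats are polynomials on each cell of $\mathcal T$. For each $K\in\mathcal T$, take also an orthogonal basis of $\mathbb P$ on $K$ with norms $h_K$, and assign it the level of $K$.

A coefficient vector $\mathbf x$ determines a combination $\varphi$ of active trial hats and a cellwise polynomial $P$. Put $\Phi\mathbf x=I(\varphi+P)$. Define $\Psi\mathbf y=I(\psi+P')$ in the same way with test hats. Define the matrix $\mathbf B$ by
$$\mathbf y^\top\mathbf B\mathbf x=B(\Phi\mathbf x,\Psi\mathbf y).$$

**Lemma 11.** (a) Every $v\in V_{\mathcal T}$ can be written as $v=\Phi\mathbf x=\Psi\mathbf y$ with $|\mathbf x|\lesssim\|v\|_X$ and $|\mathbf y|\lesssim\|v\|_Y$. Conversely, $\|\Psi\mathbf y\|_Y\lesssim|\mathbf y|$ for every $\mathbf y$.

(b) Let $\mathbf x$ and $\mathbf y$ be supported on levels $j$ and $j'$. Let $\mathcal T^i$ be the level-$i$ cells of $\mathcal T$. Then
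$$\eta^0(\Phi\mathbf x;\mathcal T^i)\lesssim2^{-|i-j|/4}|\mathbf x|,\qquad\eta^*(\Psi\mathbf y;\mathcal T^i)\lesssim2^{-|i-j'|/4}|\mathbf y|,\tag{16}$$
$$|\mathbf y^\top\mathbf B\mathbf x|\lesssim2^{-|j-j'|/8}|\mathbf x||\mathbf y|.\tag{17}$$

(c) We have $|\Phi\mathbf x|_{\mathcal T}\lesssim|\mathbf B\mathbf x|$ and $\ker\mathbf B=\ker\Phi$. All nonzero singular values of $\mathbf B$ are $\simeq1$.

*Proof.* We begin with (b). A combination $\varphi$ of level-$j$ hats satisfies the standard inverse estimate $\|\varrho^{\alpha/2}\hat\varphi\|\lesssim2^{j(\alpha-1)}|\mathbf x|$ for $0\le\alpha<3/2$. Use $\alpha=3/4$ and $\alpha=5/4$. Since $\min(4^i,4^{-i}\varrho^2)\le4^{i(1-\alpha)}\varrho^\alpha$, Lemma 8(a) gives
$$\Big(\sum_{K\text{ of level }i}\beta_K^\infty(\varphi)^2\Big)^{1/2}\lesssim2^{-|i-j|/4}|\mathbf x|.\tag{18}$$
The same holds for $\psi$. Because $\varphi=0$ for $t\le0$ and $\psi=0$ for $t\ge T$, we also get
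$$|B(\varphi,\psi)|\le\int\varrho|\hat\varphi||\hat\psi|\lesssim2^{-|j-j'|/4}|\mathbf x||\mathbf y| .$$

Lemma 8(c) and inverse estimates give
$$\|I\varphi-\varphi\|_{E(K)}+\eta^0(I\varphi;K)+\eta^0(\varphi;K)\lesssim\beta_K^\infty(\varphi),$$
and likewise for $\psi$ with $\eta^*$. The parts $IP$ and $IP'$ affect only levels within 3 of $j$ and $j'$. This proves (16), and the same bounds for $\|\Phi\mathbf x-\varphi\|_{E(\mathcal T^i)}$ and $\|\Psi\mathbf y-\psi\|_{E(\mathcal T^i)}$. Now write
$$B(\Phi\mathbf x,\Psi\mathbf y)=B(\Phi\mathbf x-\varphi,\Psi\mathbf y)+B(\varphi,\Psi\mathbf y-\psi)+B(\varphi,\psi).$$
Apply (2) to the first term and (1), which holds for any polynomial degree, to the second. Summing over $i$ gives (17).

(a) The converse bound follows from (18) and Lemma 8(b). Given $v$, let $v_j$ be a combination of all level-$j$ test hats. Its value at each vertex is that of the $L^2$ projection of $v$ onto $\Lambda$ on one adjacent level-$j$ cell. Put $v_{-1}=0$. This construction is locally $L^2$-stable and reproduces $\Lambda$ away from $\Sigma$ and $t=T$. With (7), every cell $K$ of level $j$ satisfies
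$$h_K^{-1}\big(\|v-v_j\|_K+\|v-v_{j-1}\|_K\big)\lesssim\beta_K(v).$$
Expand each $v_j-v_{j-1}$ in level-$j$ hats, and let $\psi$ be the sum of all active terms. Its coefficient vector has norm $\lesssim\|v\|_Y$.

Let $K\in\mathcal T$ have level $j$, and consider the hats that do not vanish on $K$. By the grading, those of level $<j$ are active. Those of level $>j$ are inactive. So on $K$, the function $\psi$ is $v_{j-1}$ plus some terms of $v_j-v_{j-1}$, and $h_K^{-1}\|v-\psi\|_K\lesssim\beta_K(v)$. Take $P'=\Pi(v-\psi)$. Then $I(\psi+P')=v$. The trial case follows by reversing time.

(c) Let $\delta=\Phi\mathbf x$. By (a), the number $M$ in Proposition 9 is $\lesssim|\mathbf B\mathbf x|$. So $|\delta|_{\mathcal T}+\|\delta\|_X\lesssim|\mathbf B\mathbf x|$. By (a) again, $\operatorname{dist}(\mathbf x,\ker\Phi)\lesssim|\mathbf B\mathbf x|$. Finally, $\mathbf B$ is bounded by (17). ∎

For $v\in V_{\mathcal T}$ define the residual vector by $\mathbf y^\top\mathbf r(v)=B(u-v,\Psi\mathbf y)$. It lies in the range of $\mathbf B$. With $\mathbf B^+$ the pseudoinverse,
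$$u_{\mathcal T}-v=\Phi\mathbf B^+\mathbf r(v),\qquad|u_{\mathcal T}-v|_{\mathcal T}\lesssim|\mathbf r(v)|.\tag{19}$$

## 8. Instance optimality

The next proof uses matrix compression, as in adaptive wavelet methods [5].

**Proposition 12.** For every $\epsilon>0$ there is $C_\epsilon$ with the following property. For every mesh $\mathcal T$ and every $\mathcal R\subset\mathcal T$ there is $\mathcal R^+\subset\mathcal T$ with
$$\#\mathcal R^+\le C_\epsilon\#\mathcal R,\qquad\eta_{\mathcal T}(\mathcal T\setminus\mathcal R^+)\le\epsilon\,\eta_{\mathcal T}+Ce(\mathcal T\setminus\mathcal R).$$

*Proof.* Fix an integer $n$. Only constants written $C_n$ depend on it.

Generating functions of level $j$ have supports of diameter $\lesssim2^{-j}$. By (17), dropping the blocks with large level difference approximates $\mathbf B$ in norm by matrices with boundedly many nonzero entries per row and column. For a small fixed $\omega>0$, Lemma 11(c) shows that
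$$\mathbf B^+=\omega\sum_{i\ge0}(1-\omega\mathbf B^\top\mathbf B)^i\mathbf B^\top$$
converges geometrically, uniformly in $\mathcal T$. Hence there is a matrix $\mathbf C$ with $\|\mathbf C-\mathbf B^+\|\le2^{-n}$ and at most $C_n$ nonzero entries per column.

By (2), each entry of $\mathbf r=\mathbf r(Iu)$ is a sum of terms $B_K(u-Iu,\cdot)$. Keep only the terms for which $K\in\mathcal N^2(\mathcal R)$ and the levels of $K$ and of the entry differ by at most $n$. The resulting vector $\mathbf r'$ has at most $C_n\#\mathcal R$ nonzero entries. By (16) and Lemma 4, $|\mathbf r|\lesssim e(\mathcal T)$ and
$$|\mathbf r-\mathbf r'|\lesssim Z:=2^{-n/4}e(\mathcal T)+e(\mathcal T\setminus\mathcal R).$$
So $\mathbf x=\mathbf C\mathbf r'$ has at most $C_n\#\mathcal R$ nonzero entries, $|\mathbf x|\lesssim e(\mathcal T)$, and $|\mathbf B^+\mathbf r-\mathbf x|\lesssim Z$.

Let $\mathcal R^+$ consist of $\mathcal N^3(\mathcal R)$ and all cells $K$ with the following property: some generating function used by $\mathbf x$ has level within $n$ of that of $K$ and has $\eta^0(\cdot\,;K)\ne0$. Then $\#\mathcal R^+\le C_n\#\mathcal R$. By (19),
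$$u_{\mathcal T}=Iu+\Phi\mathbf x+\Phi(\mathbf B^+\mathbf r-\mathbf x).$$
By Lemma 6 and (16), the three terms contribute $\lesssim e(\mathcal T\setminus\mathcal R)$, $\lesssim2^{-n/4}|\mathbf x|$ and $\lesssim Z$ to $\eta_{\mathcal T}(\mathcal T\setminus\mathcal R^+)$. Use Theorem 1 and take $n$ large. ∎

We also need a closure estimate. Its proof follows Binev, Dahmen and DeVore [1].

**Lemma 13.** $\#\mathcal T_\ell^\circ\lesssim\sum_{k<\ell}\#\mathcal M_k$.

*Proof.* Measure distances between centres. Each $K\in\mathcal T_\ell^\circ$ is linked to a cell $M(K)$, marked in the step in which $K$ is split, by a chain of touching cells of increasing level. So $h_{M(K)}\le h_K$ and $\operatorname{dist}(K,M(K))\lesssim h_K$.

Put $M_0=M(K)$ and $M_{i+1}=M(\text{parent of }M_i)$. These cells were marked at strictly decreasing steps, and the sequence ends at level 0. Also $h_{M_{i+1}}\le2h_{M_i}$ and $\operatorname{dist}(M_i,M_{i+1})\lesssim h_{M_i}$. Stop at the first index at which $\sum_ih_{M_i}\ge h_K$. All cells used satisfy $h_{M_i}\le h_K$ and $\operatorname{dist}(K,M_i)\le Ch_K$.

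Give the weight $h_M/h_K$ to each pair of a cell $K\in\mathcal T_\ell^\circ$ and a marked cell $M$ with these two properties. Each $K$ has total weight at least 1. Each $M$ has total weight $\lesssim\sum_{j\ge0}2^{-j}$. ∎

**Proof of Theorem 2(b).** Let $\mathcal T_*$ be any mesh. For an integer $n$ put
$$\mathcal R_k=(\mathcal T_k\setminus\mathcal T_{k+n})\cap\mathcal T_*^\circ .$$
A cell of $\mathcal T_k\setminus\mathcal R_k$ belongs to $\mathcal T_{k+n}$ or lies in a cell of $\mathcal T_*$. By Theorem 1, Theorem 2(a) and (6),
$$e(\mathcal T_k\setminus\mathcal R_k)\lesssim\rho^n\eta_k+\mathcal E_{\mathcal T_*}.$$
Apply Proposition 12 with $\epsilon=\frac12\sqrt{1-\theta}$. We can fix $n$ and $c_1>0$ so that $\mathcal E_{\mathcal T_*}\le c_1\eta_k$ implies
$$\eta_k(\mathcal T_k\setminus\mathcal R_k^+)^2\le(1-\theta)\eta_k^2 .$$
Then $\mathcal R_k^+$ satisfies the marking criterion, and so $\#\mathcal M_k\lesssim\#\mathcal R_k$.

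A cell belongs to $\mathcal R_k$ only if it is split in one of the steps $k,\dots,k+n-1$. Thus each cell of $\mathcal T_*^\circ$ lies in at most $n$ of the sets $\mathcal R_k$. If $\mathcal E_{\mathcal T_*}\le c_1\eta_k$ for all $k<\ell$, Lemma 13 therefore gives
$$\#\mathcal T_\ell-\#\mathcal T_0\le C_2(\#\mathcal T_*-\#\mathcal T_0).$$

Take $c=1/(2C_2)$, and let $\mathcal T_*$ attain $\mathcal E^{\rm opt}(c(\#\mathcal T_\ell-\#\mathcal T_0))$. The case $\mathcal T_\ell=\mathcal T_0$ is trivial. Otherwise the last inequality fails, so $c_1\eta_k<\mathcal E_{\mathcal T_*}$ for some $k<\ell$. By (6), $\mathcal E_\ell\lesssim\eta_k\lesssim\mathcal E_{\mathcal T_*}$. ∎

## 9. Optimal computational cost

One pass down the tree $\mathcal T^\uparrow$ evaluates a sum of active hats on all cells. Since $\#\mathcal T^\uparrow\le2\#\mathcal T$, the maps $\Phi,\Psi,\mathbf B$ and their transposes cost $O(\#\mathcal T)$ operations. So does one step of
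$$v\leftarrow v+\omega\,\Phi\mathbf B^\top\mathbf r(v),$$
where $\omega$ minimizes the norm of the new residual $(1-\omega\mathbf B\mathbf B^\top)\mathbf r(v)$. By Lemma 11(c), each step reduces $|\mathbf r(v)|$ by a fixed factor.

**Inexact algorithm.** Fix a sufficiently small $\mu\in(0,1]$, independent of the data and of $r$. Solve exactly on $\mathcal T_0$. On each later mesh, start from the previous iterate. For each iterate $v$:

1. If $|\mathbf r(v)|+\eta(v;\mathcal T)\le{\rm tol}$, stop.
2. Otherwise, if $|\mathbf r(v)|\le\mu\,\eta(v;\mathcal T)$, mark using $\eta(v;\cdot)$ and refine.
3. Otherwise, do one more iteration.

Estimation and refinement have linear cost. So does marking with $C_{\rm mark}=2$, by binning [23].

**Proof of Theorem 3.** Whenever marking occurs, (3) and (19) give
$$|\eta(v;\mathcal U)-\eta_{\mathcal T}(\mathcal U)|\le C\mu\,\eta(v;\mathcal T)\qquad\text{for all }\mathcal U\subset\mathcal T.$$
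For small $\mu$, the marked set therefore satisfies the exact criterion with parameter $\theta/2$, which is all that §6 uses. Also, every set satisfying the exact criterion with parameter $(1+\theta)/2$ satisfies the inexact one with $\theta$, which is all that §8 uses. So Theorem 2 holds for these meshes. For this argument, continue a terminated run by the exact algorithm. At termination, (19) and Theorem 1 give the stated error bound.

Let $v$ be the last iterate on $\mathcal T_k$, and suppose the algorithm continues. Then $\eta(v;\mathcal T_k)\simeq\eta_k\gtrsim{\rm tol}$. Split $\phi\in V_{\mathcal T_{k+1}}$ as $I\phi+(\phi-I\phi)$, with $I$ the projection for $\mathcal T_k$. Lemma 8 gives
$$\|I\phi\|_{Y(\mathcal T_k)}+\|\phi-I\phi\|_{E(\mathcal T_k)}\lesssim\|\phi\|_{Y(\mathcal T_{k+1})},$$
where the inverse estimate applies because cells are split at most once. By Lemma 11(a) and (1), the initial residual on $\mathcal T_{k+1}$ has norm $\lesssim\eta_k$.

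One of the two tests succeeds as soon as $|\mathbf r|\le\mu\,{\rm tol}/2$. Hence $O(1+\log^+(\eta_k/{\rm tol}))$ iterations are made on $\mathcal T_{k+1}$. Theorem 2(b) gives $\#\mathcal T_{k+1}\lesssim\#\mathcal T_k\lesssim(A_r/\eta_k)^{1/r}$. The work after the first mesh is therefore bounded by a multiple of
$$\sum_k\Big(\frac{A_r}{\eta_k}\Big)^{1/r}\Big(1+\log^+\frac{\eta_k}{\rm tol}\Big)\lesssim\Big(\frac{A_r}{\rm tol}\Big)^{1/r}\sum_k\Big(\frac{\rm tol}{\eta_k}\Big)^{1/(2r)},$$
with constants now depending on $r$. The sums run over the steps at which the algorithm continues. There $\eta_k\gtrsim{\rm tol}$, so linear convergence shows that there are finitely many such steps. As in [14], it also bounds the last sum by a geometric series. ∎
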